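\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}

\title[Smooth media among measurable ones]{Rigidity of smooth media among bounded measurable ones in the fractional Calder\'on problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

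\begin{document}

\begin{abstract}
We show that partial exterior data for a fractional power of an elliptic operator determine a smooth nontrapping medium in $\R^n$, $n\geq 2$, among all bounded measurable, uniformly elliptic, anisotropic media, up to a bi-Lipschitz change of variables. The competing medium need not be continuous or close to the smooth one, and unique continuation may fail in it. The same conclusion holds for the classical Dirichlet-to-Neumann maps in any band of frequencies. If trapping is allowed, the medium is determined on the geodesic convex hull of the measurement set. As a consequence, nondispersive lossless cloaks of bounded contrast cannot work over a frequency band, even approximately. The proof replaces unique continuation in the rough medium by Varadhan's formula and a degree argument.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the Calder\'on problem \cite{Cal80} and its fractional version for coefficients that are only bounded and measurable. Railo and Zimmermann developed a low regularity theory for the fractional conductivity equation, and asked whether an analogue of the Astala--P\"aiv\"arinta theorem holds for it in every dimension \cite[Question 1.10]{RZ24}. We take up this question for the other standard nonlocal model, the fractional powers of an anisotropic operator in divergence form. We answer it when one of the two media being compared is smooth and nontrapping and the other is arbitrary.

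A \emph{medium} is a pair $\m=(A,\rho)$ of a measurable symmetric matrix field and a measurable function on $\R^n$ such that
\[
 \kappa I\leq A\leq \kappa^{-1}I,\qquad \kappa\leq\rho\leq\kappa^{-1}\qquad\text{a.e.}
\]
for some \emph{ellipticity constant} $\kappa>0$. We call $\m$ \emph{smooth} if $A,\rho\in C^\infty$, \emph{isotropic} if $A=\gamma I$ with a scalar $\gamma$, and \emph{Euclidean} on a set where it equals $(I,1)$. Its \emph{metric} is $g=\rho A^{-1}$, and its operator is
\[
 L=-\rho^{-1}\Div(A\nabla\,\cdot\,),
\]
which is self-adjoint in $L^2(\R^n,\rho\,dx)$. The conductivity operators ($\rho=1$) and the Laplace--Beltrami operators ($\rho=\sqrt{\det g}$) are special cases.

On a bounded Lipschitz domain $\Omega$, the classical problem at frequency $\omega\geq0$ is
\begin{equation}\label{eq: local}
 \Div(A\nabla u)+\omega^2\rho u=0\quad\text{in }\Omega,\qquad u=f\quad\text{on }\partial\Omega.
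\end{equation}
If $\omega^2$ is not a Dirichlet eigenvalue, it has a Dirichlet-to-Neumann (DN) map $\Lambda_\m(\omega)\colon f\mapsto A\nabla u\cdot\nu|_{\partial\Omega}$. Calder\'on's problem is the case $\omega=0$. For $0<s<1$ and $\Omega_e=\R^n\setminus\overline\Omega$, the fractional problem is
\begin{equation}\label{eq: nonlocal}
 L^su=0\quad\text{in }\Omega,\qquad u=f\quad\text{in }\Omega_e,
\end{equation}
and its DN map is $\Lambda^s_\m f=\rho L^su$ (see Section~\ref{sec: direct}). Neither kind of data changes if $\m$ is replaced by
\[
 F_*\m=\left(\frac{DF\,A\,DF^T}{|\det DF|},\ \frac{\rho}{|\det DF|}\right)\circ F^{-1},
\]
where $F$ is a bi-Lipschitz homeomorphism of $\R^n$ which moves only a compact subset of $\Omega$. The inverse problem is to recover $\m$ up to this gauge.

\subsection{Regularity theory for local and fractional Calder\'on problems}

In the plane, the zero frequency data determine a bounded measurable conductivity, up to gauge if it is anisotropic \cite{AP06,ALP05}. For $n\geq3$, uniqueness for scalar conductivities was proved in the smooth case in \cite{SU87}, in the Lipschitz case in \cite{CR16}, and in $W^{1,n}$ in \cite{Hab15,CJLT26}. The last two works together settle Brown's conjecture. Some H\"older classes are reached for $n=3$ in \cite{Liu26}, and smooth anisotropic conductivities are treated in \cite{OAI26b}. Some regularity is necessary, according to the following recent result.

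\begin{theorem}[{\cite{OAI26a}}]
There are two different bounded measurable, uniformly elliptic, scalar conductivities on a ball in $\R^3$ with the same DN map at zero frequency.
\end{theorem}

The fractional Calder\'on problem goes back to \cite{GSU20}. For the operator with kernel $\gamma^{1/2}(x)\gamma^{1/2}(y)|x-y|^{-n-2s}$, uniqueness was proved in \cite{RZ24} when $\gamma^{1/2}-1\in H^{s,n/s}$ and $\gamma$ is continuous a.e. in the measurement set. These assumptions have since been removed.

\begin{theorem}[Uhlmann--Zimmermann \cite{UZ26}]
Let $\Omega$ be bounded and open, and let $W\subset\Omega_e$ be nonempty and open. The DN map of this operator, with sources and measurements in $W$, determines a uniformly elliptic $\gamma\in L^\infty(\R^n)$.
\end{theorem}

That proof uses the product form of the kernel, which makes the unique continuation property (UCP) of $(-\Delta)^s$ available however rough $\gamma$ is. The kernel of $L^s$ has no such form. The inverse problem for \eqref{eq: nonlocal}, studied from \cite{GLX17} on, has instead been solved in two other ways. One is to reduce it to the zero frequency problem \cite{GU21,CGRU23}, so that it inherits the regularity assumptions above. The other is to reduce it to the wave equation, which gives uniqueness for smooth anisotropic metrics \cite{FGKU25,FGK25}. This second route ends in the boundary control method \cite{Bel87,BK92,KKL01}, which reaches metrics in the Zygmund class $C^2_*$ \cite{AKK04}.

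The boundary control method applies Tataru's UCP \cite{Tat95} in \emph{both} media. For measurable coefficients this is impossible when $n\geq3$: even a H\"older continuous medium can have a compactly supported eigenfunction \cite{Fil01}, and such a state is never seen from outside.

\subsection{Main results}

A smooth medium is \emph{nontrapping} if no unit speed geodesic ray $c\colon[0,\infty)\to\R^n$ of its metric is bounded. This condition allows conjugate points. An open set is \emph{bounded in one direction} if it lies between two parallel hyperplanes.

\begin{theorem}[Global uniqueness]\label{thm: global}
Let $n\geq2$ and $0<s<1$. Let $\Omega\subset\R^n$ be open and bounded in one direction, and let $K\subset\Omega$ be a compact set with connected complement. Let $\m_1,\m_2$ be media which are Euclidean outside $K$, and assume that $\m_1$ is smooth and nontrapping. Let $W_1,W_2\subset\Omega_e$ be nonempty open sets. Then
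\[
 \Lambda^s_{\m_1}f|_{W_2}=\Lambda^s_{\m_2}f|_{W_2}\qquad\text{for all }f\in C_c^\infty(W_1)
\]
if and only if $\m_2=F_*\m_1$ for a bi-Lipschitz homeomorphism $F$ of $\R^n$ which is the identity outside $K$. If both media are isotropic, this means that $\m_1=\m_2$ a.e.
\end{theorem}

Inside $K$ nothing is assumed of $\m_2$ beyond measurability and ellipticity, and the sets $W_1,W_2$ may be disjoint. To the best of our knowledge the result is new for $n\geq3$ even when $\m_1$ is Euclidean.

Theorem~\ref{thm: global} follows from a statement about the wave equation which has no geometric hypothesis. Call a set \emph{convex} for a smooth medium if it contains every minimizing geodesic whose endpoints it contains.

\begin{theorem}[Uniqueness on the convex hull]\label{thm: hull}
Let $n\geq2$, let $\m_1$ be a smooth medium and let $\m_2$ be any medium. Let $W\subset\R^n$ be a nonempty open set on which $\rho_1=\rho_2$, and suppose that
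\begin{equation}\label{eq: wave data}
 \cos(t\sqrt{L_1})\phi=\cos(t\sqrt{L_2})\phi\quad\text{in }W,\qquad t\in\R,\ \phi\in C_c^\infty(W).
\end{equation}
Then there are an open set $O\supset W$, convex for $\m_1$, and a bi-Lipschitz map $F\colon O\to\R^n$, equal to the identity on $W$, such that $\m_2=F_*\m_1$ a.e. in $F(O)$.
\end{theorem}

The theorem also applies to classical boundary measurements.

\begin{corollary}[Classical data]\label{cor: classical}
Let $n\geq2$ and let $\Omega$ be a bounded Lipschitz domain. Let $\m_1$ be smooth, nontrapping and Euclidean outside a compact set, and let $\m_2$ be any medium equal to $\m_1$ in $\Omega_e$. If $\Lambda_{\m_1}(\omega)=\Lambda_{\m_2}(\omega)$ for all $\omega$ in a bounded infinite set, then $\m_2=F_*\m_1$ for a bi-Lipschitz homeomorphism $F$ of $\R^n$ which is the identity in $\Omega_e$.
\end{corollary}

Uniform ellipticity cannot be dropped, because singular transformation cloaks work at all frequencies \cite{GKLU07}. Their regularizations \cite{KOVW10} have contrast tending to infinity. The next corollary shows that this is unavoidable for every design, including arbitrarily fine composites. Limits on broadband cloaking of another kind, for dispersive media in the quasistatic regime, are proved in \cite{CM17}.

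\begin{corollary}[No broadband cloaking]\label{cor: cloak}
Let $n\geq2$ and let $\Omega$ be a bounded Lipschitz domain. Let $B\Subset\Omega$ be a ball carrying smooth coefficients $(A_0,\rho_0)$ whose metric is not flat. For every $\kappa>0$ and every open interval $J\subset(0,\infty)$ there is $\eps>0$ with the following property. If $\m$ has ellipticity constant $\kappa$ and equals $(A_0,\rho_0)$ in $B$, then
\[
 \|\Lambda_\m(\omega)-\Lambda_{(I,1)}(\omega)\|_{H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)}\geq\eps
\]
for some $\omega\in J$ at which both maps are defined.
\end{corollary}

Theorem~\ref{thm: hull} is proved in Section~\ref{sec: hull}, and the other results in Section~\ref{sec: global}.

\subsection{On the contributions of this work}

As in the boundary control method, the data define an isometry $U$ which sends waves in $\m_1$ to waves in $\m_2$. Without the UCP in $\m_2$ we do not know that $U$ is onto. The task is to show that $U$ is nevertheless a change of variables. We do so along a minimizing geodesic whose ends lie where this is already known. There are three steps.
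\begin{enumerate}[(i)]
 \item By Varadhan's formula, which Norris \cite{Nor97} proved for measurable coefficients, the rough medium has no shortcut between the two ends. Waves sent from both ends then localize $U$, and $Uu=w\cdot(u\circ\pi)$ near the geodesic, for some map $\pi$ and some weight $w$.
 \item The lower bound in Varadhan's formula forces $w>0$.
 \item Positivity makes $\pi$ a branched covering. It has one sheet over the ends of the geodesic, so it is a homeomorphism.
\end{enumerate}
The UCP is only ever used in the smooth medium.

Several ingredients are borrowed. Localization by intersecting domains of influence is standard in the boundary control method \cite{KKL01}. The proof that $\pi$ is open adapts Fuglede's theorem on harmonic morphisms \cite{Fug78}. The reduction of fractional data to wave data is a variant of the moment argument in \cite{FGKU25,FGK25}. Intertwining operators that are \emph{assumed} to preserve positivity are identified with isometries of manifolds in \cite{ABtE12}. Advancing through convexity is familiar from \cite{UV16}, and rigidity of the flat wave equation among \emph{smooth} competitors is studied in \cite{ORS24}.

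\subsection{Further discussion and open problems}

Our results fall short of a full Astala--P\"aiv\"arinta theorem in two ways. We prove nothing when both media are merely measurable. Also, Theorem~\ref{thm: hull} does not reach behind a convex barrier, such as a bulb attached by a narrow neck. Some trapping is harmless (see Remark~\ref{rem: trapping}), but the general case remains.

\begin{question}
Does Theorem~\ref{thm: global} hold for every smooth medium $\m_1$?
\end{question}

Corollary~\ref{cor: cloak} is proved by compactness, so it gives no value for $\eps$.

\begin{question}
How fast can $\eps$ in Corollary~\ref{cor: cloak} tend to zero as $\kappa\to0$?
\end{question}

\section{Preliminaries}

\subsection{Basic notation}

All functions are real valued, and $\supp$ denotes the essential support. For a medium $\m$ we write $\Hi=L^2(\R^n,\rho\,dx)$, with inner product $\ip{\cdot}{\cdot}$, and
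\[
 \En(u,v)=\int A\nabla u\cdot\nabla v\,dx,\qquad u,v\in H^1(\R^n).
\]
The operator $L$ is the nonnegative self-adjoint operator in $\Hi$ associated with $\En$, and $C(t)=\cos(t\sqrt L)$. The \emph{intrinsic distance} is
\[
 d(x,y)=\sup\{\varphi(x)-\varphi(y)\,;\ \varphi\text{ Lipschitz},\ A\nabla\varphi\cdot\nabla\varphi\leq\rho\text{ a.e.}\}.
\]
It is comparable to $|x-y|$. For a smooth medium it is the distance of the complete Riemannian metric $g$. A subscript $j$ refers to the medium $\m_j$, and $B_j(y,r)$ is the closed ball for $d_j$.

\subsection{Waves and heat flow}

The following facts require no regularity.

\begin{theorem}[Measurable media]\label{thm: measurable}
Let $\m$ be any medium.
\begin{enumerate}[(i)]
 \item\label{it: speed} \emph{(Finite speed \cite{Stu95,Sik04}.)} If $u\in\Hi$ is supported in a closed set $S$, then $C(t)u$ is supported in $\{d(\cdot,S)\leq|t|\}$. For every measurable set $S'$,
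 \[
  \|1_{S'}e^{-tL}u\|\leq e^{-d(S,S')^2/4t}\|u\|.
 \]
 \item\label{it: varadhan} \emph{(Varadhan's formula \cite{Nor97}.)} The kernel $p_t$ of $e^{-tL}$ with respect to $\rho\,dx$ is continuous and positive, and $4t\log p_t(x,y)\to-d(x,y)^2$ locally uniformly in $(x,y)$ as $t\to0$.
 \item\label{it: harnack} \emph{(De Giorgi--Nash--Moser \cite{Dav89,GT01}.)} Every $u\in\bigcap_kD(L^k)$ is bounded and continuous. Nonnegative weak solutions of $Lu=0$ in a connected open set satisfy Harnack's inequality on its compact subsets.
\end{enumerate}
\end{theorem}

The next lemma is the standard consequence of Tataru's theorem.

\begin{lemma}[Controllability]\label{lem: control}
Let $\m$ be smooth, let $Y$ be a nonempty open set and let $r>0$. The closed span of $\{C(t)\phi\,;\ 0\leq t<r,\ \phi\in C_c^\infty(Y)\}$ consists of all $u\in\Hi$ that vanish outside $\{d(\cdot,Y)<r\}$.
\end{lemma}

\begin{proof}
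Elements of the span vanish outside this set by finite speed. If $u$ is orthogonal to the span, then $v(t)=C(t)u$ solves $(\partial_t^2+L)v=0$ and vanishes on $(-r,r)\times Y$. The global form of Tataru's theorem \cite{Tat95} (see \cite{KKL01,HLOS18}) states that such a solution vanishes where $d(x,Y)<r-|t|$. Hence $u=0$ in $\{d(\cdot,Y)<r\}$.
\end{proof}

\subsection{Discrete open maps}

A map is \emph{discrete} if its fibers are discrete sets. We use the following form of the \v Cernavski\u\i--V\"ais\"al\"a theorem; see \cite{Vai66} and \cite[Section I.4]{Ric93}.

\begin{theorem}\label{thm: vaisala}
Let $V',V\subset\R^n$ be connected open sets, and let $\pi\colon V'\to V$ be continuous, open and discrete. Then the local degrees $i(z,\pi)$, $z\in V'$, are nonzero and have the same sign. If $\pi$ is also proper, then $\sum_{z\in\pi^{-1}(x)}i(z,\pi)$ does not depend on $x\in V$.
\end{theorem}

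\subsection{Direct problem}\label{sec: direct}

Let $0<s<1$ and $\En^s(u,v)=\ip{L^{s/2}u}{L^{s/2}v}$. The spectral theorem gives
\[
 \En^s(u,u)=\frac{\sin\pi s}{\pi}\int_0^\infty\inf_{v\in H^1}\big(\|u-v\|^2+t\,\En(v,v)\big)\,\frac{dt}{t^{1+s}}.
\]
Comparing with the Euclidean medium, we see that $D(L^{s/2})=H^s(\R^n)$ and that $\En^s(u,u)$ is comparable to $\|(-\Delta)^{s/2}u\|_{L^2}^2$.

Let $\Omega$ be bounded in one direction, and let $\widetilde H^s(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in $H^s(\R^n)$. The fractional Poincar\'e inequality \cite[Theorem 2.2]{RZ23} shows that $\En^s$ is coercive on $\widetilde H^s(\Omega)$. So for each $f\in H^s(\R^n)$ there is a unique $u_f\in f+\widetilde H^s(\Omega)$ which is $\En^s$-orthogonal to $\widetilde H^s(\Omega)$. This is the solution of \eqref{eq: nonlocal}. The DN map $\Lambda^s_\m\colon H^s(\R^n)\to H^{-s}(\R^n)$ is defined by
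\[
 (\Lambda^s_\m f)(h)=\En^s(u_f,h)=\En^s(u_f,u_h).
\]
It is symmetric, and the distribution $\Lambda^s_\m f$ vanishes in $\Omega$.

\section{Low regularity uniqueness on the convex hull}\label{sec: hull}

The hypotheses of Theorem~\ref{thm: hull} are in force throughout this section. Geodesics are those of $\m_1$.

\subsection{The intertwining isometry}

\begin{lemma}[Intertwining]\label{lem: U}
There is a linear isometry $U\colon\Hi_1\to\Hi_2$ such that $U\phi=\phi$ for $\phi\in C_c(W)$ and $Ue^{-tL_1}=e^{-tL_2}U$, $UC_1(t)=C_2(t)U$. Both $U$ and $U^*$ preserve $H^1(\R^n)$, and $\En_2(Uu,Uv)=\En_1(u,v)$. If $u\in C_c^\infty(\R^n)$, then $Uu$ is continuous and $L_2Uu=UL_1u$.
\end{lemma}

\begin{proof}
Since $2C(t)C(t')=C(t+t')+C(t-t')$ and $\rho_1=\rho_2$ in $W$, the hypothesis \eqref{eq: wave data} gives
\[
 \ip{C_1(t)\phi}{C_1(t')\psi}_1=\ip{C_2(t)\phi}{C_2(t')\psi}_2,\qquad\phi,\psi\in C_c^\infty(W).
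\]
Hence $C_1(t)\phi\mapsto C_2(t)\phi$ defines an isometry on the span of these functions. The span is dense in $\Hi_1$ by Lemma~\ref{lem: control}. The extension $U$ intertwines $C_1(t)$ with $C_2(t)$. Therefore it intertwines the heat semigroups, which are Gaussian averages of the $C_j(t)$, and thus all Borel functions of $L_1$ and $L_2$. The same holds for $U^*$. This gives the assertions about $H^1=D(L_j^{1/2})$. If $u\in C_c^\infty$, then $Uu\in\bigcap_kD(L_2^k)$, and Theorem~\ref{thm: measurable}\ref{it: harnack} applies.
\end{proof}

\begin{definition}
An open set $V\subset\R^n$ is \emph{identified} if there is a continuous injection $F_V\colon V\to\R^n$ such that $Uu=u\circ F_V^{-1}$ for all $u\in C_c(V)$. The right hand side is extended by zero outside $F_V(V)$.
\end{definition}

The map $F_V$ is open by invariance of domain. The set $W$ is identified, with $F_W$ the identity. Let $O$ be the union of all identified sets.

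\begin{lemma}[The identified region]\label{lem: O}
The set $O$ is identified. Its map $F=F_O$ is the identity on $W$ and satisfies
\begin{equation}\label{eq: distances}
 d_2(Fy,Fy')=d_1(y,y'),\qquad y,y'\in O.
\end{equation}
In particular $F$ is bi-Lipschitz. Moreover, $\m_2=F_*\m_1$ a.e. in $F(O)$.
\end{lemma}

\begin{proof}
If $V$ is identified and $u$ is a bump function whose support shrinks to $x\in V$, then $\supp Uu$ shrinks to $F_V(x)$. So the maps $F_V$ agree on overlaps and define a continuous map $F$ on $O$. It is injective. Indeed, if $Fx=Fx'$ with $x\neq x'$, then two nonnegative bumps at $x$ and $x'$ with disjoint supports would have images with positive inner product. A partition of unity now shows that $O$ is identified.

For nonnegative bumps $u,u'$ at $y,y'\in O$ we have
\[
 \ip{e^{-tL_1}u}{u'}_1=\ip{e^{-tL_2}(u\circ F^{-1})}{u'\circ F^{-1}}_2.
\]
Varadhan's formula gives $d_1(\supp u,\supp u')=d_2(F(\supp u),F(\supp u'))$. Shrinking the supports proves \eqref{eq: distances}.

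Write $(\widetilde A,\widetilde\rho)=(F^{-1})_*\m_2$ on $O$. For $u\in C_c^\infty(O)$, Lemma~\ref{lem: U} gives
\[
 \int u^2\widetilde\rho\,dx=\int u^2\rho_1\,dx,\qquad
 \int\widetilde A\nabla u\cdot\nabla u\,dx=\int A_1\nabla u\cdot\nabla u\,dx.
\]
The first identity says that $\widetilde\rho=\rho_1$. Add the second for $u=\chi\cos(k\xi\cdot x)$ and $u=\chi\sin(k\xi\cdot x)$, where $\chi\in C_c^\infty(O)$, divide by $k^2$ and let $k\to\infty$. This gives $\widetilde A=A_1$.
\end{proof}

It remains to prove that $O$ is convex. We first record what is known about supports away from $O$. For $x\in\R^n$ let
\[
 Z(x)=\{z\in\R^n\,;\ d_2(z,Fy)\leq d_1(x,y)\text{ for all }y\in O\},
\]
and let $Z(S)=\bigcup_{x\in S}Z(x)$. The relation $z\in Z(x)$ is closed in $\R^n\times\R^n$, and $Z(S)$ is compact when $S$ is. By \eqref{eq: distances}, and by taking $y=x$ in the definition,
\begin{equation}\label{eq: Z on O}
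 Z(x)=\{Fx\},\qquad x\in O.
\end{equation}

\begin{lemma}[Supports]\label{lem: support}
If $u\in\Hi_1$ has compact support, then $\supp Uu\subset Z(\supp u)$.
\end{lemma}

\begin{proof}
Let $y\in O$, let $r>\max_{\supp u}d_1(\cdot,y)$, and let $Y\subset O$ be a small ball around $y$. By Lemma~\ref{lem: control}, $u$ is in the closed span of the $C_1(t)\phi$ with $0\leq t<r$ and $\phi\in C_c^\infty(Y)$. So $Uu$ is in the closed span of the functions $C_2(t)(\phi\circ F^{-1})$, and finite speed gives $d_2(\cdot,F(Y))\leq r$ on $\supp Uu$. Shrinking $Y$ and decreasing $r$, we obtain
\begin{equation}\label{eq: one ball}
 d_2(z,Fy)\leq\max_{\supp u}d_1(\cdot,y),\qquad z\in\supp Uu,\ y\in O.
\end{equation}

Now split $u$ into finitely many pieces whose supports lie in $\supp u$ and have $d_1$-diameter at most $\eps$. A point $z\in\supp Uu$ lies in the support of the image of one piece. Applying \eqref{eq: one ball} to that piece gives $x_\eps\in\supp u$ with $d_2(z,Fy)\leq d_1(x_\eps,y)+\eps$ for all $y\in O$. Any limit point $x$ of $x_\eps$ as $\eps\to0$ satisfies $z\in Z(x)$.
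\end{proof}

\subsection{Localization along a minimizing geodesic}

Let $c\colon[0,\ell]\to\R^n$ be a unit speed minimizing geodesic with endpoints in $O$, and put $y_0=c(0)$. After shortening $c$ slightly, we may assume that it minimizes beyond time $\ell$. Choose $0<a<b<\ell$ such that $c([0,a])$ and $c([b,\ell])$ lie in $O$.

The cut distance is continuous on the unit tangent bundle. So all geodesics with initial data close to $(y_0,\dot c(0))$ minimize on $[0,\ell]$ and end in $O$. Since $y_0$ has no conjugate point along $c$, those among them which start at a given $y$ near $y_0$ cover a neighborhood of $c([a,b])$ that is independent of $y$. Hence there are an open ball $Y\subset O$ around $y_0$ and a bounded connected open set $V\supset c([a,b])$ with the following property:
\begin{equation}\label{eq: tube}
 \begin{gathered}
 \text{for all $y\in Y$, every $x\in V$ is an interior point of}\\
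 \text{a minimizing geodesic from $y$ to a point of $O$.}
 \end{gathered}
\end{equation}
Note that $V$ meets $O$. Our goal is to show that $V$ is identified. Put $V'=Z(V)$.

\begin{lemma}[The projection]\label{lem: projection}
Let $x\in V$ and $z\in Z(x)$.
\begin{enumerate}[(i)]
 \item\label{it: equality} $d_2(z,Fy)=d_1(x,y)$ for all $y\in Y$.
 \item\label{it: first} If $x'\in\R^n$ satisfies $z\in Z(x')$ and $d_1(x',y_0)\leq d_1(x,y_0)$, then $x'=x$.
\end{enumerate}
Consequently, there is a continuous proper map $\pi\colon V'\to V$ with $\pi^{-1}(x)=Z(x)$ for all $x\in V$.
\end{lemma}

\begin{proof}
\ref{it: equality} Let $y'\in O$ be the endpoint given by \eqref{eq: tube}. By \eqref{eq: distances},
\[
 d_1(y,y')\leq d_2(Fy,z)+d_2(z,Fy')\leq d_1(y,x)+d_1(x,y')=d_1(y,y').
\]
Thus equality holds in both of the inequalities used in the middle.

\ref{it: first} By \ref{it: equality}, $d_1(x,\cdot)\leq d_1(x',\cdot)$ on $Y$. So $x$ and $x'$ have the same distance $r>0$ from $y_0$. Take $y\in Y$ on a minimizing geodesic from $y_0$ to $x'$, at a small distance $\eps>0$ from $y_0$. Then $d_1(x,y)\leq r-\eps$. Hence the path from $y_0$ through $y$ to $x$ is minimizing and has no corner at $y$. The geodesics from $y_0$ to $x$ and to $x'$ therefore have the same initial velocity and the same length, and $x=x'$.

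By \ref{it: equality} and \ref{it: first}, the sets $Z(x)$, $x\in V$, are disjoint, so $\pi$ is well defined. It is proper because $\pi^{-1}(S)=Z(S)$ for $S\subset V$. Suppose that $z_k\to z$ in $V'$, and let $x'\in\overline V$ be a limit point of $\pi(z_k)$. Then $z\in Z(x')$, and $d_1(x',y_0)=d_2(z,Fy_0)=d_1(\pi(z),y_0)$ by \ref{it: equality}. Now \ref{it: first} gives $x'=\pi(z)$, so $\pi$ is continuous.
\end{proof}

The set $V'$ is $\sigma$-compact. Functions on $V$ or $V'$ will be extended by zero.

\begin{lemma}[Weighted composition]\label{lem: composition}
Let $w=U1_V$. For every bounded Borel function $u$ on $V$,
\begin{equation}\label{eq: composition}
 Uu=w\cdot(u\circ\pi)\quad\text{a.e. in }V',\qquad Uu=0\quad\text{a.e. outside }V'.
\end{equation}
In particular, for every Borel set $S\subset V$,
\begin{equation}\label{eq: measure}
 \int_{\pi^{-1}(S)}w^2\rho_2\,dz=\int_S\rho_1\,dx.
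\end{equation}
\end{lemma}

\begin{proof}
Approximate $S$ from inside by compact sets. Lemma~\ref{lem: support} shows that $U1_S$ vanishes a.e. outside $\pi^{-1}(S)$. In the same way $U1_{V\setminus S}$ vanishes a.e. outside $\pi^{-1}(V\setminus S)$. These two sets are disjoint and the two functions add up to $w$, so $U1_S=w1_{\pi^{-1}(S)}$. Uniform approximation by simple functions gives \eqref{eq: composition}, and \eqref{eq: measure} holds because $U$ is an isometry.
\end{proof}

So far $V'$ need not be open, and $w$ could vanish or change sign. We exclude this by looking at the first arrival of heat from $y_0$.

\begin{lemma}[Positivity]\label{lem: positivity}
The set $V'$ is open, and $w$ is continuous and strictly positive on it.
\end{lemma}

\begin{proof}
Fix $z_0\in V'$, and put $x_0=\pi(z_0)$ and $r=d_1(x_0,y_0)=d_2(z_0,Fy_0)$. Choose $\chi\in C_c^\infty(V)$ with $0\leq\chi\leq1$ and $\chi=1$ on an open neighborhood $V_0$ of $x_0$. By Lemma~\ref{lem: projection}\ref{it: first}, $z_0\notin Z(B_1(y_0,r)\setminus V_0)$. Since the relation $z\in Z(x)$ is closed, there are $\eps>0$ and an open ball $N$ around $z_0$ such that
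\begin{equation}\label{eq: separation}
 N\cap Z(B\setminus V_0)=\emptyset,\qquad\text{where }B=B_1(y_0,r+4\eps).
\end{equation}
We shrink $N$ so that $N\subset B_2(Fy_0,r+\eps)$.

Let $\phi\in C_c^\infty(Y)$ be nonnegative, nonzero and supported in $B_1(y_0,\eps)$. Split the positive function $u_t=e^{-tL_1}\phi$ as
\[
 u_t=\chi u_t+(1-\chi)1_Bu_t+(1-\chi)1_{\R^n\setminus B}\,u_t.
\]
We apply $U$ to the three terms. By \eqref{eq: composition}, the image of the first is $U\chi\cdot(u_t\circ\pi)$, which is nonpositive wherever $U\chi\leq0$. The image of the second vanishes in $N$, by Lemma~\ref{lem: support} and \eqref{eq: separation}. The image of the third has norm at most $e^{-(r+3\eps)^2/4t}\|\phi\|_1$, where $\|\cdot\|_1$ is the norm of $\Hi_1$, by Theorem~\ref{thm: measurable}\ref{it: speed}. Since $Uu_t=e^{-tL_2}U\phi$, the set $S=\{z\in N\,;\ U\chi(z)\leq0\}$ satisfies
\[
 \ip{e^{-tL_2}U\phi}{1_S}_2\leq M e^{-(r+3\eps)^2/4t}
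\]
with a constant $M$ independent of $t$.

On the other hand, $U\phi=\phi\circ F^{-1}$ is nonnegative and supported in $B_2(Fy_0,\eps)$. So $d_2\leq r+2\eps$ on $S\times\supp U\phi$. If $S$ had positive measure, Varadhan's formula would give
\[
 \liminf_{t\to0}4t\log\ip{e^{-tL_2}U\phi}{1_S}_2\geq-(r+2\eps)^2,
\]
a contradiction. Thus $U\chi>0$ a.e. in $N$. It follows that $N\subset\supp U\chi\subset V'$, so $V'$ is open.

On the open neighborhood $\pi^{-1}(V_0)$ of $z_0$, the function $w$ agrees with the continuous function $U\chi$, and $L_2U\chi=w\cdot(L_1\chi)\circ\pi=0$ there. Harnack's inequality gives $w(z_0)>0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: hull}}

\begin{lemma}[One sheet]\label{lem: homeo}
The map $\pi\colon V'\to V$ is a homeomorphism.
\end{lemma}

\begin{proof}
\textbf{Step 1: $\pi$ is open.} Let $z_0\in V'$ and $x_0=\pi(z_0)$. Fix an open ball $B\Subset V$ around $x_0$, and let $G$ be the Dirichlet Green function of $L_1$ in $B$. Let $N\subset V'$ be any closed ball around $z_0$ with $\pi(N)\subset B$. Suppose that $\pi(N)$ is not a neighborhood of $x_0$, and choose $x_k\in B\setminus\pi(N)$ with $x_k\to x_0$.

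There are $u_k\in C_c^\infty(V)$ which agree with $G(\cdot,x_k)$ near the compact set $\pi(N)$. By Lemma~\ref{lem: U} and \eqref{eq: composition}, the function $h_k=Uu_k$ satisfies
\[
 h_k=w\cdot G(\pi(\cdot),x_k)>0,\qquad L_2h_k=w\cdot(L_1u_k)\circ\pi=0
\]
in the interior of $N$. Since $n\geq2$, we have $h_k(z_0)\to\infty$. By Harnack's inequality, $h_k\to\infty$ at every interior point of $N$. This forces $\pi=x_0$ in the interior of $N$. But $\pi^{-1}(x_0)$ is a null set by \eqref{eq: measure} and Lemma~\ref{lem: positivity}, a contradiction.

\textbf{Step 2: $\pi$ is discrete.} Let $x\in V$. By \eqref{eq: tube}, no point of $Y$ equals $x$ or lies in its cut locus. So the functions $d_1(\cdot,y)$, $y\in Y$, are smooth near $x$, and their gradients at $x$ fill an open subset of the unit sphere. Choose $y_1,\dots,y_n\in Y$ so that the functions $d_1(\cdot,y_i)$ are coordinates near $x$. By Lemma~\ref{lem: projection}\ref{it: equality}, the components of $\pi$ in these coordinates are the functions $d_2(\cdot,Fy_i)$. Hence $\pi$ is locally Lipschitz.

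Let $B\Subset V$ be an open ball. On the compact set $\pi^{-1}(\overline B)$, the weight $w$ is bounded below and $D\pi$ is bounded. The area formula and \eqref{eq: measure} give a constant $M$ such that, for all Borel sets $S\subset B$,
\[
 \int_S\#\pi^{-1}(x)\,dx=\int_{\pi^{-1}(S)}|\det D\pi|\,dz\leq M|S|.
\]
So $\#\pi^{-1}(x)\leq M$ for a.e. $x\in B$. Since $\pi$ is open, the set of $x\in B$ with $\#\pi^{-1}(x)>M$ is open, and therefore empty.

\textbf{Step 3: $\pi$ is bijective.} As $\pi$ is open and proper and $V$ is connected, every component of $V'$ is mapped onto $V$. By \eqref{eq: Z on O}, a point of $V\cap O$ has exactly one preimage, so $V'$ is connected. Near that preimage $\pi=F^{-1}$ is a homeomorphism, so the constant sum in Theorem~\ref{thm: vaisala} equals $\pm1$. All its terms are nonzero integers of the same sign. Hence every fiber is a single point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: hull}]
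We show that $w=1$. Let $B\Subset V$ be a ball, and let $\zeta\in C_c^\infty(V')$ equal $1$ near $\pi^{-1}(\overline B)$. By \eqref{eq: composition}, $\zeta=Uv$ with $v=(\zeta/w)\circ\pi^{-1}$. Then $v=U^*\zeta\in H^1(\R^n)$. For $\psi\in C_c^\infty(B)$, the function $U\psi$ is supported in $\pi^{-1}(\overline B)$, so
\[
 \En_1(v,\psi)=\En_2(\zeta,U\psi)=0.
\]
Thus $(1/w)\circ\pi^{-1}$ is a weak solution of $L_1v=0$ in $V$. It equals $1$ on the nonempty open set $V\cap O$, because $O$ is identified. The elliptic UCP for the smooth operator $L_1$ \cite{Aro57} gives $w=1$ on $V'$.

Now \eqref{eq: composition} says that $V$ is identified, with $F_V=\pi^{-1}$. Hence $V\subset O$, and the whole geodesic $c$ lies in $O$. This proves that $O$ is convex. The other assertions are in Lemma~\ref{lem: O}.
\end{proof}

\begin{remark}
Step 3 of Lemma~\ref{lem: homeo} is where it matters that the rough medium lives on a manifold. Glue to a Euclidean half-space two copies of the opposite half-space along the common boundary, and give each copy the coefficients $(I/2,1/2)$. Waves sent from the first half-space are equal in the two copies, so they cannot tell this space from $\R^n$. Here $\pi$ is open, discrete and proper, but it has one sheet on one side and two on the other.
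\end{remark}

\section{Global uniqueness}\label{sec: global}

\subsection{Convex sets in nontrapping media}

\begin{lemma}\label{lem: nontrapping}
Let $n\geq2$, and let $\m$ be a smooth nontrapping medium which is Euclidean in $\{|x|\geq R\}$. The only convex open set that contains $\{|x|\geq R\}$ is $\R^n$.
\end{lemma}

\begin{proof}
Let $O$ be such a set, and fix $p$ with $|p|>R$. For a unit vector $v$ at $p$, let $c_v$ be the geodesic ray with initial velocity $v$. Let $\mathcal D$ be the set of $v$ for which $c_v$ lies in $O$. It contains $p/|p|$.

The set $\mathcal D$ is open. Indeed, let $v\in\mathcal D$. Since $c_v$ is unbounded, there is a time $T$ with $|c_v(T)|>R$ and $c_v(T)\cdot\dot c_v(T)>0$. Nearby rays stay in $O$ up to time $T$ and satisfy the same two inequalities. After time $T$ they are straight lines in $\{|x|>R\}$.

The set $\mathcal D$ is closed. Let $v_k\in\mathcal D$ converge to $v$, and suppose that $t_0$ is the first time at which $x=c_v(t_0)\notin O$. Take $0<\eps<t_0$ so small that geodesics of length $4\eps$ starting near $x$ are minimizing. Put $q_k=c_{v_k}(t_0+\eps)\in O$. Continue the minimizing geodesic from $q_k$ to $x$ for a further length $\eps$, and call its endpoint $q_k'$. Then $q_k'\to c_v(t_0-\eps)\in O$. For large $k$, the point $x$ therefore lies on a minimizing geodesic with endpoints in $O$. This contradicts convexity.

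The unit sphere is connected, so every ray from $p$ lies in $O$. These rays cover $\R^n$ by the Hopf--Rinow theorem.
\end{proof}

\begin{remark}\label{rem: trapping}
The same proof works if, for one point $p$ with $|p|>R$, the directions $v$ for which $c_v$ is unbounded form a connected dense subset of the sphere. Theorem~\ref{thm: global} and Corollary~\ref{cor: classical} hold under this weaker assumption.
\end{remark}

\subsection{From fractional data to waves}

In this subsection $\Omega$, $K$, $\m_1$ and $\m_2$ are as in Theorem~\ref{thm: global}, although the regularity of $\m_1$ is not used. Put $E=\R^n\setminus K$. Every $\varphi\in C_c^\infty(E)$ lies in $D(L_j^k)$ for all $k$, with $L_j^k\varphi=(-\Delta)^k\varphi$. The spectral theorem gives a constant $c_s>0$ such that
\begin{equation}\label{eq: subordination}
 \En_j^s(u,\varphi)=c_s\int_0^\infty\ip{u-C_j(t)u}{\varphi}_j\,\frac{dt}{t^{1+2s}},\qquad u\in H^s(\R^n),\ \varphi\in C_c^\infty(E).
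\end{equation}

\begin{lemma}[Relation of solutions]\label{lem: relation}
Let $X\subset E$ be nonempty and open. Suppose that $u_1,u_2\in H^s(\R^n)$ agree in $X$, and that $\En^s_1(u_1,\varphi)=\En_2^s(u_2,\varphi)$ for all $\varphi\in C_c^\infty(X)$. Then $C_1(t)u_1=C_2(t)u_2$ in $E$ for all $t$. Moreover,
\begin{equation}\label{eq: relation}
 \En_1^s(C_1(t)u_1,\varphi)=\En_2^s(C_2(t)u_2,\varphi),\qquad t\in\R,\ \varphi\in C_c^\infty(E).
\end{equation}
\end{lemma}

\begin{proof}
The function $v(t)=C_1(t)u_1-C_2(t)u_2$ solves the Euclidean wave equation in $\R\times E$, and its Cauchy data vanish in $X$. For $\varphi\in C_c^\infty(X)$ put $D(t)=\int v(t)\varphi\,dx$. This function is smooth, all its derivatives are bounded, and it vanishes for $|t|<t_0$ with some $t_0>0$. Also $D^{(2k)}(t)=\int v(t)\Delta^k\varphi\,dx$.

Apply \eqref{eq: subordination} and the hypothesis to $\Delta^k\varphi$. This gives $\int_0^\infty D^{(2k)}(t)\,t^{-1-2s}\,dt=0$. After $2k$ integrations by parts,
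\[
 \int_{t_0}^\infty D(t)\,t^{-1-2s}\,t^{-2k}\,dt=0,\qquad k=0,1,2,\dots
\]
The Weierstrass approximation theorem in the variable $t^{-2}$ yields $D=0$ for $t>0$, and $D$ is even. So $v=0$ in $\R\times X$. Since $E$ is connected, Holmgren's theorem gives $v=0$ in $\R\times E$. Finally, \eqref{eq: relation} follows from \eqref{eq: subordination} and the identity $2C(t')C(t)=C(t'+t)+C(t'-t)$.
\end{proof}

\begin{proposition}[Reduction to wave data]\label{prop: reduction}
If $\Lambda^s_{\m_1}f|_{W_2}=\Lambda^s_{\m_2}f|_{W_2}$ for all $f\in C_c^\infty(W_1)$, then \eqref{eq: wave data} holds with $W=E$.
\end{proposition}

\begin{proof}
Write $u_f^j$ for the solution in the medium $\m_j$. For $f\in C_c^\infty(W_1)$, apply Lemma~\ref{lem: relation} to $u_f^1,u_f^2$ with $X=W_2$. It shows that $\Lambda_{\m_1}^sf=\Lambda^s_{\m_2}f$ in $E$. Both distributions vanish in $\Omega$, and $E\cup\Omega=\R^n$, so they are equal.

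By symmetry, $\Lambda^s_{\m_1}h=\Lambda_{\m_2}^sh$ in $W_1$ for every $h\in H^s(\R^n)$. So Lemma~\ref{lem: relation} applies to $u_h^1,u_h^2$ with $X=W_1$. As before, we conclude that $\Lambda^s_{\m_1}h=\Lambda_{\m_2}^sh$ on all of $\R^n$.

Now let $\phi\in C_c^\infty(\Omega_e)$ and take $h=L_1^{1-s}\phi$. Then $L_1^sh=-\Delta\phi$ vanishes in $\Omega$. Hence $u_h^1=h$ and $\Lambda^s_{\m_1}h=\Lambda^s_{\m_2}h=-\Delta\phi$. This means that $L_j^su_h^j=L_j\phi$ for $j=1,2$. By \eqref{eq: relation}, $C_1(t)L_1\phi=C_2(t)L_2\phi$ in $E$. Integrating twice in $t$ gives $C_1(t)\phi=C_2(t)\phi$ in $E$.

Since $C_j(t)$ is self-adjoint, it follows that $C_1(t)\psi=C_2(t)\psi$ in $\Omega_e$ for every $\psi\in C_c^\infty(E)$. Holmgren's theorem extends this equality to $E$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: global}}

\begin{proof}[Proof of Theorem \ref{thm: global}]
Suppose that the partial data agree. By Proposition~\ref{prop: reduction}, we can apply Theorem~\ref{thm: hull} with $W=\R^n\setminus K$. Lemma~\ref{lem: nontrapping} gives $O=\R^n$. The image of the bi-Lipschitz map $F\colon\R^n\to\R^n$ is open and closed, so $F$ is onto, and $\m_2=F_*\m_1$.

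Conversely, let $\m_2=F_*\m_1$ with $F$ as in the statement. The map $Tu=u\circ F^{-1}$ is unitary from $\Hi_1$ to $\Hi_2$ and carries $\En_1$ to $\En_2$. Hence it carries $\En_1^s$ to $\En_2^s$. For $u\in H^s(\R^n)$, the difference $Tu-u$ is supported in $K$, so it belongs to $\widetilde H^s(\Omega)$. The same is true for $T^{-1}$. Therefore $Tu_f^1=u_f^2$ for all $f\in H^s(\R^n)$, and $\Lambda^s_{\m_1}=\Lambda^s_{\m_2}$.

If both media are isotropic, then $DF\,DF^T$ is a.e. a multiple of the identity. Thus $F$ is $1$-quasiconformal. It is holomorphic if $n=2$, and a M\"obius transformation if $n\geq3$ \cite{Geh62}. As $F$ is the identity on an open set, it is the identity everywhere.
\end{proof}

\subsection{Classical data and cloaking}

\begin{proof}[Proof of Corollary \ref{cor: classical}]
The DN maps of \eqref{eq: local} are meromorphic functions of $\omega^2\in\mathbb C$. They agree on a set with a finite accumulation point, so they agree at $\omega^2=-\mu$ for every $\mu>0$.

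Let $\phi\in C_c^\infty(\Omega_e)$ and $u=(L_1+\mu)^{-1}\phi$. Replace $u$ in $\Omega$ by the solution of $(L_2+\mu)v=0$ with the same trace on $\partial\Omega$. Since the DN maps agree, the resulting function is $(L_2+\mu)^{-1}\phi$. Hence
\[
 \ip{(L_1+\mu)^{-1}\phi}{\psi}_1=\ip{(L_2+\mu)^{-1}\phi}{\psi}_2,\qquad\phi,\psi\in C_c^\infty(\Omega_e),\ \mu>0.
\]
A finite signed measure on $[0,\infty)$ is determined by its Stieltjes transform. So the spectral measures of the pair $\phi,\psi$ for $L_1$ and $L_2$ coincide, and \eqref{eq: wave data} holds with $W=\Omega_e$. We conclude with Theorem~\ref{thm: hull} and Lemma~\ref{lem: nontrapping}, as above.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: cloak}]
Suppose that the claim fails. Then there are media $(A_k,\rho_k)$ with ellipticity constant $\kappa$, equal to $(A_0,\rho_0)$ in $B$, whose DN maps are within $1/k$ of $\Lambda_{(I,1)}(\omega)$ at every $\omega\in J$ where both are defined. By the compactness and locality of $H$-convergence \cite{MT97}, we may assume that $A_k$ $H$-converges in $\Omega$ to a symmetric matrix field $A$, and that $\rho_k\to\rho$ weakly$^*$ in $L^\infty(\Omega)$. The limit, extended by $(I,1)$, is a medium $\m$ which equals $(A_0,\rho_0)$ in $B$.

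Take $\omega\in J$ such that $\omega^2$ is not a Dirichlet eigenvalue of $\m$, of $(I,1)$ or of any $(A_k,\rho_k)$. This excludes only countably many frequencies. If solutions $u_k$ of \eqref{eq: local} for $(A_k,\rho_k)$ converge weakly in $H^1(\Omega)$ to $u$, then $\rho_ku_k\to\rho u$ weakly in $L^2(\Omega)$ and strongly in $H^{-1}(\Omega)$. So $A_k\nabla u_k\to A\nabla u$ weakly, and $u$ solves the equation for $\m$. Solutions with a fixed boundary value are bounded in $H^1(\Omega)$, since otherwise a normalized subsequence would converge to a Dirichlet eigenfunction of $\m$. Hence the DN maps converge weakly to $\Lambda_\m(\omega)$, and $\Lambda_\m(\omega)=\Lambda_{(I,1)}(\omega)$.

Corollary~\ref{cor: classical} now gives $\m=F_*(I,1)$. The components of $H=F^{-1}$ satisfy
\[
 \Div(A\nabla H_i)=0,\qquad A\nabla H_i\cdot\nabla H_l=\rho\,\delta_{il}.
\]
By the first equation $H$ is smooth in $B$. By the second, $\rho_0A_0^{-1}$ is the pullback of the Euclidean metric under $H$. It is therefore flat, a contradiction.
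\end{proof}

\end{document}
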